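# Rognes' connectivity conjecture for local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rognes conjectured in 1992 that the common basis complex of $R^n$ is $(2n-4)$-connected for every local ring $R$. We disprove this in rank $6$, for an explicit finite local ring and for some regular local rings. We also prove the conjecture for all local rings with infinite residue field and, in each rank, for all local rings with sufficiently large finite residue field.

## 1. Introduction

All rings are commutative. The *common basis complex* $CB_n(R)$ has as vertices the proper nonzero free summands of $R^n$. A set of vertices is a simplex if some basis of $R^n$ contains a basis of each of them. These complexes describe the layers of Rognes' rank filtration of the spectrum $K(R)$.

**Conjecture** (Rognes [Ro, Conjecture 12.3]). If $R$ is a local ring or a Euclidean domain, then $CB_n(R)$ is $(2n-4)$-connected.

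The best previous results are as follows.

- Miller, Patzt and Wilson [MPW] proved the conjecture for fields.
- Galatius, Kupers and Randal-Williams [GKRW] proved a weaker statement, about $GL_n(R)$-homotopy orbits, for connected semilocal rings with infinite residue fields. Together, these two papers give the conjecture for semilocal principal ideal domains with infinite residue fields.
- Brück, Miller and Piterman [BMP] recently disproved the Euclidean case, for fifteen quadratic number rings. They record that for general local rings the conjecture is known for $n\le2$.

We settle the local case.

**Theorem A.** *Let $R$ be one of the following local rings:*

1. $\mathbb F_2[x_1,\dots,x_{36}]/(x_1,\dots,x_{36})^2$;
2. $\mathbb F_2[x_1,\dots,x_s]_{(x_1,\dots,x_s)}$ *or* $\mathbb Z[x_1,\dots,x_s]_{(2,x_1,\dots,x_s)}$, *with $s$ sufficiently large.*

*Then $\widetilde H_i(CB_6(R);\mathbb F_2)\ne0$ for some $i\le 8$. Hence the conjecture is false for $R$.*

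**Theorem B.** *Let $R$ be a local ring whose residue field has at least $2^{8n^3}$ elements. Then $CB_n(R)$ is $(2n-4)$-connected. In particular, the conjecture holds in all ranks for every local ring with infinite residue field.*

These results do not decide the conjecture for $\mathbb Z$, or in all ranks for $\mathbb Z_{(p)}$.

**Method.** Delcroix-Oger and Dupont [DD] obtain Lie-type operations on poset cohomology from a recursive product structure. They multiply cocycles attached to the blocks of a decomposition and then concatenate. For two blocks, this concatenation is the coboundary of the product extended by zero.

We apply the same operation to reducible tuples of matrices. Over $\mathbb F_2$ we find a cocycle $\theta$ of rank $3$ lying exactly on the boundary of the conjectured vanishing range. Its bracket $[\theta,\theta]$ lies inside that range in rank $6$, and we show that it is nonzero. Theorem B combines the recursive product structure with general position. No computer calculation is used.

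**Partial decompositions.** Let $M$ be free of finite rank over a local ring. A *partial decomposition* is a set $\tau$ of nonzero submodules whose sum is direct and is a summand of $M$. Put $\tau\le\tau'$ if every member of $\tau$ lies in a member of $\tau'$. This gives a poset $\widehat{PD}(M)$ with least element $\varnothing$ and greatest element $\{M\}$. It has the recursive structure
$$[\varnothing,\tau]\cong\prod_{X\in\tau}\widehat{PD}(X).\tag{1}$$
Let $PD(M)$ be its proper part. Extending bases successively shows that the summands occurring in any chain have a common basis. Brück, Piterman and Welker [BPW, Corollary 1.1] proved that, for local $R$,
$$CB_n(R)\simeq PD(R^n).\tag{2}$$

## 2. Linearization

In Sections 2–4, $k=\mathbb F_2$. Put $M=k^n$ and $\mathfrak g=\operatorname{End}(M)=M\otimes M^*$.

For a possibly empty chain $\sigma$ in $PD(M)$, let $\mathfrak p_\sigma\subseteq\mathfrak g$ consist of the endomorphisms preserving every subspace that occurs in $\sigma$. A *coefficient system* $\mathcal N$ consists of vector spaces $\mathcal N_\sigma$ and compatible maps $\mathcal N_\sigma\to\mathcal N_{\sigma'}$ for $\sigma'\subseteq\sigma$. We write $\widetilde H_*(\mathcal N)$ for the homology of $\bigoplus_\sigma\mathcal N_\sigma$, with $\sigma$ in degree $|\sigma|-1$.

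**Proposition 2.1.** *Let $N=n^2$ and $R=k[x_1,\dots,x_N]/(x_1,\dots,x_N)^2$. If $\widetilde H_i(PD(R^n);k)=0$ for $i\le d$, then $\widetilde H_i(\mathfrak p^{\otimes j})=0$ for $i\le d-j$.*

*Proof.* The kernel of $GL_n(R)\to GL_n(k)$ is the additive group $\mathfrak g^N$. Since chains have common bases, this group acts transitively on the chains of $PD(R^n)$ with a given reduction $\sigma$. The stabilizer of $\sigma\otimes R$ is $\mathfrak p_\sigma^N$. Therefore
$$\widetilde H_*(PD(R^n);k)=\widetilde H_*\big(k[(\mathfrak g/\mathfrak p)^N]\big),$$
where $k[-]$ denotes the free vector space on a set.

Let $\Psi$ be a functor from vector spaces of dimension at most $N$ to vector spaces. Every object of the source is a retract of $k^N$. By Yoneda's lemma, $\Psi$ is a quotient of a direct sum of copies of
$$Y\mapsto k[\operatorname{Hom}(k^N,Y)]=k[Y^N].$$
Repeating with kernels gives a left resolution of $\Psi$ by such sums. Hence $\widetilde H_i(\Psi(\mathfrak g/\mathfrak p))=0$ for $i\le d$.

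This applies to $\Psi(Y)=Y^{\otimes b}$ for every $b\ge0$. Now use the exact sequence $0\to\mathfrak p\to\mathfrak g\to\mathfrak g/\mathfrak p\to0$, in which $\mathfrak g$ is constant. Induction on $a$ gives
$$\widetilde H_i\big(\mathfrak p^{\otimes a}\otimes(\mathfrak g/\mathfrak p)^{\otimes b}\big)=0\qquad(i\le d-a,\ b\ge0).\qquad∎$$

To compute $\widetilde H_*(\mathfrak p^{\otimes j})$ we use a resolution due to Lusztig [Lu].

**Lemma 2.2.** *For a finite-dimensional vector space $V$ there is a complex*
$$L(V)=\bigoplus_{0\ne A\subseteq V}D(A),$$
*with $D(A)$ in degree $\dim A-1$, with the following property. For every subspace $X$, the terms with $A\subseteq X$ form a subcomplex $L(X)$ resolving $X$, compatibly with inclusions.*

*Proof.* Choose a complete flag $(V_i)$. Filter the functor $X\mapsto X$ on the poset of subspaces by $X\cap V_i$. The $i$-th quotient is $k$ if $X$ meets $\Omega_i=V_i\setminus V_{i-1}$, and is zero otherwise.

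This quotient is resolved by the positive-degree part of the Orlik–Solomon complex of the vector configuration $X\cap\Omega_i$. The $a$-th term is $\bigoplus OS^a(A\cap\Omega_i)$, summed over the $a$-dimensional subspaces $A\subseteq X$ [OT, §3.1]. These are projective functors of $X$, so the horseshoe lemma assembles the resolutions. ∎

Exactness determines the first three terms.

- For a line $A$, we have $D(A)=A$. We identify a line with its nonzero vector.
- For a plane $P$, the space $D(P)$ has one nonzero element, also written $P$. Its boundary is the sum of the three lines in $P$.
- For $\dim A=3$, an element of $D(A)$ is a set of planes in $A$ covering each nonzero vector an even number of times. Its boundary is the sum of these planes.

Put $C=L(M)\otimes L(M^*)$. Let $C_\sigma$ be the subcomplex spanned by the $D(A)\otimes D(B)$ with $A\otimes B\subseteq\mathfrak p_\sigma$.

**Lemma 2.3.** *The complex $C_\sigma$ resolves $\mathfrak p_\sigma$.*

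*Proof.* Choose a common basis $(e_i)$ for $\sigma$. The space $\mathfrak p_\sigma$ is spanned by matrix units. If $A$ and $B$ have coordinate supports $I$ and $J$, then $A\otimes B\subseteq\mathfrak p_\sigma$ exactly when $e_i\otimes e_j^*\in\mathfrak p_\sigma$ for all $(i,j)\in I\times J$.

Let $L^I$ be the subquotient of $L(M)$ given by the subspaces with support exactly $I$. It is acyclic for $|I|\ge2$. Indeed, by induction, the inclusion of $\bigoplus_{i\in I}ke_i$ into the part of $L(k^I)$ with smaller support is a quasi-isomorphism. By Lemma 2.2, so is its inclusion into $L(k^I)$.

The same holds for $M^*$. Filter $C_\sigma$ by $|I|+|J|$. All pieces are acyclic except the matrix units in $\mathfrak p_\sigma$, which lie in degree zero. ∎

The complex $C^{\otimes j}$ is a sum of spaces $D(c)$ indexed by *configurations*
$$c=(A_i,B_i)_{1\le i\le j},\qquad 0\ne A_i\subseteq M,\quad 0\ne B_i\subseteq M^*.$$
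The degree of $c$ is $\sum_i(\dim A_i+\dim B_i-2)$. A *face* of $c$ is obtained by replacing one of its spaces by a nonzero hyperplane in that space. If all the spaces have dimension at most $2$, we identify $c$ with the generator of $D(c)$.

Call $c$ *reducible* if some proper nonzero subspace of $M$ is invariant under all $A_i\otimes B_i$. The reducible configurations span a subcomplex $C_j^{\rm red}\subseteq C^{\otimes j}$.

**Proposition 2.4.** *For $j\ge1$,*
$$\widetilde H_{d-1}(\mathfrak p^{\otimes j})\cong H_d(C^{\otimes j}/C_j^{\rm red}).$$

*Proof.* By Lemma 2.3, the left side is computed by the total complex of $\bigoplus_\sigma C_\sigma^{\otimes j}$. Filter this complex by configuration degree. The piece indexed by $c$ is $D(c)\otimes\widetilde C_*(PD^c)$, where $PD^c\subseteq PD(M)$ consists of the partial decompositions into invariant subspaces.

If $c$ is irreducible, then $PD^c$ is empty, and its reduced chain complex is $k$ in degree $-1$. It remains to show that $PD^c$ is contractible for reducible $c$. Regard $M$ as a module over the unital algebra generated by the $A_i\otimes B_i$.

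If $M$ is not semisimple, its socle $S$ is proper and meets every nonzero submodule nontrivially. Then
$$\tau\ \ge\ \{X\cap S:X\in\tau\}\ \le\ \{S\}$$
contracts $PD^c$.

Suppose $M$ is semisimple. It is not a sum of $t\ge2$ isomorphic simple modules, because the algebra contains an element of rank one, and in that case every rank would be divisible by $t$. So $M=S\oplus S'$, where $S$ is an isotypic component and $S'\ne0$ is the sum of the others. Every submodule splits along this decomposition. Hence
$$\tau\ \ge\ \{X\cap S,\ X\cap S':X\in\tau\}\setminus\{0\}\ \le\ \{S,S'\}$$
contracts $PD^c$. ∎

Call $c$ *spanning* if $\sum A_i=M$ and $\sum B_i=M^*$. Call a nonempty proper set $J$ of indices *closed* if $A_i\perp B_l$ whenever $i\in J$ and $l\notin J$.

**Lemma 2.5.** *A configuration is reducible if and only if it is not spanning or has a closed set.*

*Proof.* A subspace $X$ is invariant exactly when, for each $i$, either $A_i\subseteq X$ or $B_i\perp X$.

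If $c$ is not spanning, then $\sum A_i$ or $(\sum B_i)^\perp$ is proper, nonzero and invariant. If $J$ is closed, then $\sum_{i\in J}A_i$ is proper, nonzero and invariant. Conversely, if $c$ is spanning and $X$ is proper, nonzero and invariant, then $\{i:B_i\not\perp X\}$ is closed. ∎

## 3. A cocycle and its bracket

### 3.1. The cocycle

Call a configuration $((A_1,B_1),(A_2,B_2))$ *perfect* if:

- one of $A_1,A_2$ is a line $w$ and the other is a plane;
- one of $B_1,B_2$ is a line $\varphi$ and the other is a plane;
- the evaluation pairing between the external direct sums $A_1\oplus A_2$ and $B_1\oplus B_2$ is nondegenerate.

Define a cochain $\theta$ of degree $2$ on $C^{\otimes2}$. It is zero on configurations that are not perfect. On a perfect configuration,
$$\theta=\varphi(w)+\varepsilon,\qquad
\varepsilon=\begin{cases}1&\text{if $w$ and $\varphi$ have the same index,}\\0&\text{otherwise.}\end{cases}$$

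**Lemma 3.1.** *(a) We have $\theta\circ\partial=0$. (b) If $A_1\perp B_2$ or $A_2\perp B_1$, then $\theta=0$.*

*Proof.* (a) Let $c$ have degree $3$ and a perfect face. Exchanging the roles of $M$ and $M^*$ if necessary, we may assume that $B_1,B_2$ are a line $\varphi$ and a plane in some order, and that $\dim A_1+\dim A_2=4$.

The evaluation map $A_1\oplus A_2\to(B_1\oplus B_2)^*$ is onto. Its kernel therefore has one nonzero vector $(u_1,u_2)$. The face replacing $A_i$ by a hyperplane $H$ is perfect exactly when $u_i\notin H$. No other face is perfect.

Suppose $A_1$ and $A_2$ are planes. If $u_i\ne0$, exactly two lines in $A_i$ give perfect faces. Their sum is $u_i$, and they have the same $\varepsilon$. Their total contribution is $\varphi(u_i)$. If $u_i=0$, the contribution is $0=\varphi(u_i)$. Thus
$$\theta(\partial c)=\varphi(u_1)+\varphi(u_2)=0,$$
because $(u_1,u_2)$ is in the kernel.

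Otherwise one space $A_i$ has dimension $3$ and the other is a line. Then $\theta$ is constant on the perfect faces, and $u_i\ne0$. An element of $D(c)$ is a set $\mathcal S$ of planes in $A_i$ covering each nonzero vector evenly. Counting incidences shows that $3|\mathcal S|$, and hence $|\mathcal S|$, is even. So an even number of planes in $\mathcal S$ avoid $u_i$, and their contributions cancel.

(b) By symmetry in the two indices, consider a perfect configuration with $A_1\perp B_2$. Nondegeneracy gives $\dim A_1\le\dim B_1$. If equality holds, then $\varepsilon=1$, and the pairing matrix is block triangular with $\varphi(w)$ as a diagonal block. Hence $\varphi(w)=1$. If the inequality is strict, then $A_1=w$ and $B_2=\varphi$, so $\varepsilon=\varphi(w)=0$. In both cases $\theta=0$. ∎

### 3.2. The bracket

Now let $M=k^6$ and $j=4$. Define a cochain $f$ of degree $4$ on $C^{\otimes4}$ by
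$$f=\begin{cases}\theta\otimes\theta&\text{on configurations for which $\{1,2\}$ or $\{3,4\}$ is closed,}\\0&\text{on all others.}\end{cases}$$
Put $[\theta,\theta]=f\circ\partial$.

**Lemma 3.2.** *The cochain $f$ vanishes on non-spanning configurations. The cochain $[\theta,\theta]$ vanishes on $C_4^{\rm red}$, and so is a cocycle of degree $5$ on $C^{\otimes4}/C_4^{\rm red}$.*

*Proof.* Suppose $f(c')\ne0$. The $6\times6$ pairing matrix of $c'$ is block triangular with invertible diagonal blocks, so $c'$ is spanning. By Lemma 3.1(b), no closed set of $c'$ separates $1$ from $2$, or $3$ from $4$.

Let $c$ be reducible of degree $5$. We may assume that it has a face $c'$ with $f(c')\ne0$. Then $c$ is spanning, so it has a closed set $J$ by Lemma 2.5. This set is closed for every face of $c$, including $c'$. Hence $J=\{1,2\}$ or $J=\{3,4\}$.

It follows that $f$ agrees with $\theta\otimes\theta$ on every face of $c$. By Lemma 3.1(a), $f\circ\partial$ vanishes on $D(c)$. ∎

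### 3.3. A cycle detecting the bracket

Let $e_1,\dots,e_6$ be the standard basis, and put
$$w=e_1,\quad P=\langle e_2,e_3\rangle,\quad \varphi=e_2^*,\quad Q=\langle e_1^*,e_3^*\rangle,$$
$$w'=e_4,\quad P'=\langle e_5,e_6\rangle,\quad \varphi'=e_5^*,\quad Q'=\langle e_4^*,e_6^*\rangle.$$
Let $W=\langle w,w'\rangle$ and $\Phi=\langle\varphi,\varphi'\rangle$. For nonzero subspaces $A,A'\subseteq W$ and $B,B'\subseteq\Phi$, write
$$[A,A';B,B']=\big((A,B),(P,Q),(A',B'),(P',Q')\big).$$
Consider the following chain of degree $5$:
$$\begin{aligned}z={}&[W,w';\varphi,\varphi']+[w+w',W;\varphi,\varphi']+[W,w;\varphi,\varphi']\\
&+[w',w;\Phi,\varphi']+[w',w;\varphi+\varphi',\Phi]+[w',w;\Phi,\varphi].\end{aligned}$$

We have $M=W\oplus P\oplus P'$ and $M^*=\Phi\oplus Q\oplus Q'$. So any face that shrinks $P$, $P'$, $Q$ or $Q'$ is non-spanning. Each term of $z$ therefore has exactly two spanning faces. For the first three terms, the pairs $(A,A')$ in these faces are the consecutive entries of
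$$(w,w'),\quad(w+w',w'),\quad(w+w',w),\quad(w',w).$$
The last three terms exchange $\varphi$ and $\varphi'$ in the same way. The sum telescopes:
$$\partial z=c_0+c_1+(\text{non-spanning terms}),$$
where
$$c_0=[w,w';\varphi,\varphi'],\qquad c_1=[w',w;\varphi',\varphi].$$

The set $\{1,2\}$ is closed for $c_0$, and $\{2,3\}$ is closed for $c_1$. So $z$ is a cycle modulo $C_4^{\rm red}$.

Both halves of $c_0$ are perfect, with $\varepsilon=1$ and $\varphi(w)=\varphi'(w')=0$. Hence $f(c_0)=1$. In $c_1$ we have $A_1=w'\perp Q=B_2$, so $f(c_1)=0$ by Lemma 3.1(b). Therefore
$$[\theta,\theta](z)=1.$$

**Proof of Theorem A(1).** We have shown that $H_5(C^{\otimes4}/C_4^{\rm red})\ne0$. By Proposition 2.4, $\widetilde H_4(\mathfrak p^{\otimes4})\ne0$. Apply Proposition 2.1 with $n=6$, $d=8$ and $j=4$. It shows that $\widetilde H_i(PD(R^6);k)\ne0$ for some $i\le8$. Now use (2). ∎

## 4. Regular local rings

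**Proof of Theorem A(2).** Let $\Lambda$ be $\mathbb F_2$ or $\mathbb Z$. Work in the category of local $\Lambda$-algebras with residue field $k$ and local homomorphisms. The functor $S\mapsto\mathfrak m_S$ to sets has the left adjoint
$$X\mapsto\Lambda\{X\}:=\Lambda[X]_{(2,X)}.$$

Suppose that $\widetilde H_i(PD(\Lambda\{X\}^6);k)=0$ for $i\le8$, for arbitrarily large finite sets $X$. By retracts and filtered colimits, this then holds for every set $X$.

Let $R$ be the ring in part (1), and let $R_\bullet\to R$ be the simplicial resolution given by the adjunction. Each $R_t$ has the form $\Lambda\{X\}$. The map $\mathfrak m_{R_\bullet}\to\mathfrak m_R$ is a homotopy equivalence of simplicial sets.

Fix a chain $\sigma$ in $PD(k^6)$, and lift a common basis for it to $\Lambda\{\varnothing\}$. The set of lifts of $\sigma$ over $S$ is then naturally $K(S)/K_\sigma(S)$. Here $K(S)$ is the kernel of $GL_6(S)\to GL_6(k)$, and $K_\sigma(S)$ is the stabilizer of the chosen lift.

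As sets, both groups are naturally finite powers of $\mathfrak m_S$. So $K(R_\bullet)\to K(R)$ and $K_\sigma(R_\bullet)\to K_\sigma(R)$ are weak equivalences of simplicial groups. The induced map of coset spaces is then a weak equivalence too.

Consequently the double complex $\widetilde C_*(PD(R_\bullet^6);k)$ computes $\widetilde H_*(PD(R^6);k)$. By assumption, its total homology vanishes in degrees at most $8$. This contradicts part (1). ∎

## 5. Large residue fields

Let $R$ satisfy the hypothesis of Theorem B, and let $M$ be free of rank $n\ge2$. A bar denotes reduction modulo the maximal ideal. Homology now has integer coefficients.

Let $\operatorname{Sub}(M)$ be the poset of summands of $M$, and let $T(M)$ be the order complex of its proper part. The *double building* $T^2(M)\subseteq T(M)*T(M)$ consists of the pairs of flags $(F,G)$ for which every $F_i+G_j$ is a summand.

Such a pair has a common basis. Indeed, the surjection $F_i\oplus G_j\to F_i+G_j$ splits, so $F_i\cap G_j$ is a summand. Comparing ranks shows that it reduces to $\bar F_i\cap\bar G_j$. Choose a common basis of the reduced flags, and lift each vector into the smallest $F_i\cap G_j$ whose reduction contains it.

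The route through the double building follows [GKRW] and [MPW]. We need to extend the general position argument to finite residue fields, and the comparison with $CB_n(R)$ beyond principal ideal domains.

We use three topological facts.

- **Fibre lemma** (Quillen; see [Bj]). A poset map whose inverse images of principal upper sets are all $d$-connected induces isomorphisms on $\pi_i$ for $i\le d$. The same holds with lower sets.
- **Carrier lemma** [Bj]. Assign $d$-connected subcomplexes of a target, monotonically, to the cells of a regular cell complex. Then a carried map exists on the $(d+1)$-skeleton, and any two carried maps are homotopic on the $d$-skeleton.
- **Conic complexes** [BF, Theorem 1]. If every subcomplex with at most $2d+2$ vertices lies in the closed star of a vertex, then the simplicial complex is $d$-connected.

### 5.1. General position

**Proposition 5.1.** *The complex $T^2(M)$ is $(2n-4)$-connected.*

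*Proof.* Let $\sigma$ be a possibly empty simplex of $T^2(M)$. Its *labels* are $M$ and the summands occurring in $\sigma$. There are at most $2n-1$ labels, and every sum of labels is a summand.

Consider finite indexed families of vectors, each vector carrying a label that contains it. For a family $U$, let $V_U$ be the sum of its labels. Call a family *$\sigma$-generic* if, for every subfamily $S$ and every sum $W$ of labels (including $0$), there is $U\subseteq S$ with
$$\dim(\bar W+\langle\bar S\rangle)=\dim(\bar W+\bar V_U)+|S\setminus U|.\tag{3}$$
Generic families have three properties.

(i) *Every subfamily $S$ spans a summand.* Take $W=0$ in (3), and put $\rho=\dim\langle\bar S\rangle$. The module $V_U+\langle S\setminus U\rangle$ contains $S$ and has $\rho$ generators. These generators must be independent modulo the maximal ideal. So this module is a summand of rank $\rho$, and it equals $\langle S\rangle$ by Nakayama's lemma.

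(ii) *Any $n$ vectors with the same label $V$ span $V$.* Take $W=0$ in (3). Whether or not $U$ is empty, the right side is at least $\operatorname{rk}V$.

(iii) *One may adjoin a vector $v$ with label $V$ if $\bar v$ avoids every $\bar W+\langle\bar S\rangle$ that does not contain $\bar V$.* To check (3) for $S\cup\{v\}$, keep the same $U$ when $\bar V\not\subseteq\bar W+\langle\bar S\rangle$. Otherwise take the $U$ for $(S,W+V)$ and add $v$ to it.

A *marking* assigns to every nonzero summand $V$ an $n$-tuple of vectors in $V$, labelled by $V$. For a finite set $a$ of markings, let $S(\sigma,a)$ be the family of their vectors whose labels are labels of $\sigma$. Let $E(\sigma)$ be the simplicial complex of those $a$ for which $S(\sigma,a)$ is $\sigma$-generic. If $\sigma'\subseteq\sigma$, then $E(\sigma)\subseteq E(\sigma')$.

Take a subcomplex of $E(\sigma)$ with at most $4n-6$ vertices. Construct a new marking by choosing its vectors for the labels of $\sigma$ one at a time, as in (iii). Here $S$ ranges over all subfamilies of the old vectors with these labels and the vectors already chosen. Each choice must avoid at most
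$$2^{2n-1}\cdot2^{n(2n-1)(4n-5)}<2^{8n^3}$$
proper subspaces of $\bar V$. This is possible by the hypothesis on the residue field. The given subcomplex lies in the star of the new marking. Hence $E(\sigma)$ is $(2n-4)$-connected.

Form the cell complex
$$Z=\bigcup_{\sigma\ne\varnothing}\sigma\times E(\sigma)\subseteq T^2(M)\times E(\varnothing).$$
On face posets, the inverse image of $\{\tau:\tau\supseteq\sigma\}$ under the first projection retracts onto $E(\sigma)$, by $(\tau,a)\ge(\sigma,a)$. By the fibre lemma, $\operatorname{pr}_1:Z\to T^2(M)$ induces isomorphisms on $\pi_i$ for $i\le2n-4$.

For a nonempty simplex $a\in E(\sigma)$, let $\Gamma(\sigma,a)$ be the poset of proper nonzero summands spanned by subfamilies of $S(\sigma,a)$. By (i), (ii) and Nakayama's lemma, reduction identifies it with the proper part of a geometric lattice of rank $n$. It is therefore $(n-3)$-connected.

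The join $\Gamma(\sigma,a)*\Gamma(\sigma,a)$ is thus $(2n-4)$-connected. It lies in $T^2(M)$ by (i), contains $\sigma$ by (ii), and is monotone in $(\sigma,a)$.

The carrier lemma gives a map $g$ from the $(2n-3)$-skeleton of $E(\varnothing)$ to $T^2(M)$, carried by $\Gamma(\varnothing,a)*\Gamma(\varnothing,a)$. On the $(2n-4)$-skeleton of $Z$, both $\operatorname{pr}_1$ and $g\circ\operatorname{pr}_2$ are carried by $\Gamma(\sigma,a)*\Gamma(\sigma,a)$. They are therefore homotopic there. The second factors through a $(2n-4)$-connected space. So $\operatorname{pr}_1$ is also trivial on $\pi_i$ for $i\le2n-4$, which proves the proposition. ∎

### 5.2. Ordered decompositions

For a bounded poset $P$, let $c(P)$ be the complex of strict chains from its least to its greatest element. A chain with $p$ steps has degree $p$, and the differential deletes interior elements. Thus $H_p(c(P))$ is the reduced homology of the proper part in degree $p-2$. There is a natural Künneth equivalence $c(P\times Q)\simeq c(P)\otimes c(Q)$.

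We define three double complexes.

- $\mathcal B_1$ is a sum over ordered decompositions $\pi=(M_1,\dots,M_r)$ of $M$, with $r\ge1$. The summand for $\pi$ is spanned by the chains $\varnothing=\tau_0<\dots<\tau_p\le\pi$ in $\widehat{PD}(M)$ for which $\tau_p$ spans $M$. Its differential deletes each $\tau_i$ with $i\ge1$. A chain whose last element does not span is set to zero.
- $\mathcal B_2=\bigoplus_\pi c\big(\prod_i\operatorname{Sub}(M_i)\big)$, where each product is embedded in $\operatorname{Sub}(M)$ by direct sum.
- $\mathcal B_3=\bigoplus_Gc(\operatorname{Sub}(M;G))$, summed over flags $0=G_0<\dots<G_r=M$. Here $\operatorname{Sub}(M;G)$ consists of the summands $Y$ for which every $Y+G_i$ is a summand.

In each case the horizontal degree is $r$. The horizontal differential is the alternating sum of the maps that merge adjacent blocks or delete an interior term of $G$.

By construction $H_p(\mathcal B_3)=\widetilde H_{p-3}(T^2(M))$. By Proposition 5.1 this vanishes for $p<2n$.

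**Lemma 5.2.** *There are quasi-isomorphisms $\mathcal B_1\to\mathcal B_2\to\mathcal B_3$.*

*Proof.* The first map takes spans. The summand of $\mathcal B_1$ for $\pi$ is the chain complex of $[\varnothing,\pi]$ relative to the union of the nerves of two subposets: the nonempty elements and the non-spanning elements. The span map to $\prod_i\operatorname{Sub}(M_i)$ has the section $\iota(Y_1,\dots,Y_r)=\{Y_i:Y_i\ne0\}$, and $\tau\le\iota(\operatorname{span}\tau)$. This homotopy preserves both subposets. So the first map is a quasi-isomorphism on each summand.

The second map sends $\pi$ to the flag $G_i=M_1\oplus\dots\oplus M_i$. It suffices to show, for each $G$, that
$$\bigoplus_{\pi\mapsto G}c\Big(\prod_i\operatorname{Sub}(M_i)\Big)\longrightarrow c(\operatorname{Sub}(M;G))$$
is a quasi-isomorphism. We use induction on $r$. For $r=1$ the map is the identity.

Let $r\ge2$, $V=G_1$ and $P=\operatorname{Sub}(M;G)$. For each complement $X$ of $V$, put
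$$P_X=\operatorname{Sub}(V)\times\operatorname{Sub}(X;G\cap X)\subseteq P.$$
By induction and the Künneth equivalence, it suffices to treat $\bigoplus_Xc(P_X)\to c(P)$. We use the homotopy complementation argument of Björner and Walker [BW].

In either $P$ or $P_X$, let $N$ be the subposet of proper nonzero elements that are not complements of $V$. Its subposet $N_0=\{Y\in N:Y+V\ne M\}$ contracts by $Y\le Y+V\ge V$. For $Y\in N\setminus N_0$ we have $Y\cap V\ne0$, and the poset $\{U\in N_0:U\subseteq Y\}$ contracts by
$$U\le U+(Y\cap V)\ge Y\cap V.$$
The middle term is a summand, because it is the inverse image of $(U+V)/V$ under the surjection $Y\to M/V$. Its sum with $G_i$ is $U+G_i$ for $i\ge1$, so it belongs to $P$. The same applies to $Y\cap V$, and these operations preserve $P_X$. By the fibre lemma, $N$ is contractible.

The complements of $V$ form an antichain. Hence $c(P)$ is quasi-isomorphic to its quotient
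$$\bigoplus_X c([0,X])\otimes c([X,M]).$$
In $P_X$ the only complement of $V$ is $X$. The intervals $[0,X]$ and $[X,M]$ are the same in $P_X$ and in $P$. So $\bigoplus_Xc(P_X)$ maps quasi-isomorphically onto the same quotient. ∎

### 5.3. Proof of Theorem B

Put $h(M)=c(\widehat{PD}(M))$. We show by induction on $n$ that $H_p(h(M))=0$ for $p<2n-1$. In rank one, $h(M)$ is $\mathbb Z$ in degree $1$.

Let $n\ge2$. Filter $\mathcal B_1$ by the number of blocks of the last element $\tau$ of a chain. The piece indexed by $\tau$ is
$$c([\varnothing,\tau])\otimes O(\tau),$$
where $O(\tau)$ is the complex of ordered set partitions of $\tau$. This is the shifted reduced chain complex of the Coxeter sphere of dimension $|\tau|-2$. Its homology is $\mathbb Z$ in degree $|\tau|$.

Suppose $\tau\ne\{M\}$. By (1) and induction, the piece indexed by $\tau$ has no homology below degree
$$\sum_{X\in\tau}(2\operatorname{rk}X-1)+|\tau|=2n.$$
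These pieces form a subcomplex of $\mathcal B_1$, and the quotient is $h(M)$ shifted up by one. By Lemma 5.2, $\mathcal B_1$ also has no homology below degree $2n$. The long exact sequence completes the induction. (For principal ideal domains, [BMP, §2.2] uses a related decomposition in the opposite direction.)

By (2), $\widetilde H_i(CB_n(R);\mathbb Z)=0$ for $i\le2n-4$. It remains to prove simple connectivity for $n\ge3$.

Since simplices of $T^2(M)$ have common bases, there is a simplicial map $T^2(M)\to CB_n(R)$ identifying the two copies of each summand. Every edge of $CB_n(R)$ lifts. The two copies of each vertex are joined by an edge, which this map collapses. Hence every edge loop lifts up to homotopy. By Proposition 5.1, $T^2(M)$ is simply connected, and therefore so is $CB_n(R)$. The Hurewicz theorem finishes the proof. ∎
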